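\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\affine}{\mathbb{A}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\title[The Cassels--Swinnerton-Dyer conjecture]{The Cassels--Swinnerton-Dyer Conjecture over Function Fields of $p$-adic Curves}
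\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Cassels--Swinnerton-Dyer conjecture over the function field of any curve over a $p$-adic field with $p\geq 5$: a cubic form, in any number of variables, which has a nontrivial zero over an extension of degree prime to $3$ has one over the ground field. The same holds for curves over $\cc((t_1))\cdots((t_m))$.

These results come from a local-global principle for cubic hypersurfaces with a zero-cycle of degree one. It is valid for curves over any complete discretely valued field of characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a cubic form over a field $K$. We call $f$ \emph{isotropic} if it has a nontrivial zero. A form that is isotropic over a quadratic extension of $K$ is isotropic over $K$, as one sees from the line joining two conjugate zeros. Cassels and Swinnerton-Dyer conjectured that the same is true of every extension of degree prime to $3$ (see \cite{Coray}).

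\subsection{The Conjecture}

\begin{de}
A field $K$ \emph{has property} (CS) if every cubic form over $K$ that is isotropic over a finite extension of degree prime to $3$ is isotropic over $K$.
\end{de}

The case of cubic surfaces was settled recently, after reductions by Coray and Voisin.

\begin{thm}[Alexeev--Schreieder \cite{AS}]\label{surfaces}
The conjecture holds over every field for cubic forms in at most four variables.
\end{thm}

(Fewer variables reduce to four, by passing from $f$ to $f+tz^3$ over $K((t))$.) In an arbitrary number of variables much less is known. Coray \cite{Coray} showed that (CS) passes from a residue field to a complete discretely valued field, so that it holds for local fields. The conjecture then follows for those forms over global fields that satisfy the Hasse principle, such as the ones treated in \cite{TianHasse}.

\subsection{Function Fields over Complete Fields}

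In this paper we prove the conjecture over a class of function fields, with no condition on the number of variables or on the singularities.

\begin{thm}\label{main}
Let $k_0$ be a finite extension of $\qq_p$ with $p\geq5$, an algebraically closed field of characteristic zero, or a real closed field. Let $k=k_0((t_1))\cdots((t_m))$ with $m\geq0$. Then every extension of $k$ of transcendence degree at most one has property \emph{(CS)}.
\end{thm}

Examples are $\qq_p(x)$ and $\cc((t))(x)$. The function fields in the theorem are not henselian, and their cohomological dimension is unbounded as $m$ grows. The main step is the following local-global principle.

\begin{thm}\label{LG}
Let $k$ be a complete discretely valued field of characteristic zero and $F$ the function field of a curve over $k$. A cubic form over $F$ is isotropic if and only if
\begin{enumerate}
\item it is isotropic over a finite extension of degree prime to $3$; and
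\item it is isotropic over the completion $F_v$, for every nontrivial absolute value $v$ that extends the given one on $k$ or is trivial on $k$.
\end{enumerate}
\end{thm}

\begin{thm}\label{transfer}
Let $k$ be a complete discretely valued field of characteristic zero with residue field $\kappa$. If all extensions of $\kappa$ of transcendence degree at most one have property \emph{(CS)}, then so do all such extensions of $k$.
\end{thm}

These two theorems hold in every residue characteristic. The restriction $p\geq5$ enters only when we check the hypothesis of Theorem \ref{transfer} for finite $\kappa$. We do not prove the conjecture over arbitrary fields, and we obtain nothing over number fields.

\subsection{The Method}

We use patching, as developed by Harbater, Hartmann and Krashen \cite{HHK}, in the form given to it by Mehmeti \cite{Mehmeti}. In those papers, two local points are made to agree on an overlap by a transitive action of a rational group. A cubic hypersurface has no such action in general, and the point of degree prime to $3$ has to take its place.

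In section \ref{residual} we show that, once a rational point is available, a point of degree $r$ can be exchanged for one of degree $r-1$. Residual intersection with curves is Coray's method; our curves are tangent to the hypersurface, and are found from a linear system like the one in Mestre's construction of covers with alternating group \cite{Mestre}. The chord and tangent operations are those of Segre and Manin \cite{Manin}. In section \ref{approx} we use the exchange to find a point on the overlap that can be approximated from both sides. Section \ref{patching} proves Theorem \ref{LG}, and section \ref{complete} proves Theorem \ref{transfer}. The input needed for finite residue fields is deduced in section \ref{finite} from Theorem \ref{surfaces} and a theorem of Tian \cite{Tian}.

\section{Residual Points on Cubic Hypersurfaces}\label{residual}

In this section all fields are infinite, of characteristic different from $2$ and $3$. Let $f$ be a cubic form on a vector space $V$ of dimension $N\geq4$. Write $X\subset\pp^{N-1}$ for the hypersurface $f=0$ and $X^\circ$ for its smooth locus. We use the same letter for a point and for a vector representing it. Define linear forms $T_P$ by
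\[
f(sP+tQ)=s^3f(P)+s^2t\,T_P(Q)+st^2\,T_Q(P)+t^3f(Q).
\]

\subsection{Chords and Tangents}

We call $X$ \emph{admissible} if it is geometrically normal and is not geometrically a cone. A general plane section is then smooth.

\begin{lem}\label{adm}
If $f$ is anisotropic over $K$, then $X$ is admissible.
\end{lem}

\begin{proof}
The vertices are the solutions $v$ of the linear equations $\partial_vf=0$, which are defined over $K$. So $X$ is not a cone.

Suppose that $f$ has a linear factor over $\bar K$. When suitably normalized, its coefficients are roots of cubic polynomials over $K$, so they are separable over $K$. A product of three linear forms defines a cone. So the linear factor is unique and is defined over $K$, which is impossible.

Thus $X$ is geometrically integral. If it were not geometrically normal, a general plane section would be a geometrically integral singular cubic curve. The singular scheme of this curve has length at most two and only one geometric point, which would be rational.
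\end{proof}

From now on $X$ is admissible. A line is \emph{transversal} if it meets $X$ in three distinct geometric points; these lie in $X^\circ$. For $P,Q\in X$, the line $PQ$ is transversal exactly when $T_P(Q)T_Q(P)\neq0$, and we then write $P\circ Q$ for the third point. For any $P\in X^\circ$ this condition holds for general $Q$, because the nonzero quadric $\partial_Pf$ cannot vanish on $X$. The map $Q\mapsto P\circ Q$ is an involution of this open set of points $Q$.

\begin{prop}[Koll\'ar \cite{Kollar}]\label{kollar}
\emph{(1)} If $X$ has a point over a field $L$, it is unirational over $L$.

\emph{(2)} For general $P\in X$, the tangent section $D_P=X\cap\{T_P=0\}$ is geometrically irreducible with a double point at $P$. For general $P$ and $Q$, the map $\circ:D_P\times D_Q\dashrightarrow X$ is dominant.
\end{prop}

\begin{lem}\label{coset}
Let $G$ be a subset of an abelian group, closed under $(g,g')\mapsto-g-g'$. Then $G$ contains every sum $\sum n_ig_i$ with $g_i\in G$ and $\sum n_i\equiv1\pmod 3$.
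\end{lem}

\begin{proof}
Since $g+g'-g''=-(-g-g')-g''$, the set $G$ is empty or a coset $g_0+G_0$ of a subgroup. Since $-2g_0\in G$, we have $3g_0\in G_0$.
\end{proof}

\subsection{\'Etale Points and Curves}

Let $\Omega$ be a finite product of fields containing the ground field. Conditions over $\Omega$ are always imposed on each factor.

An \emph{\'etale point of degree $r$} over $\Omega$ is a point $W\in X^\circ(R)$, where $R$ is a finite \'etale $\Omega$-algebra of constant rank $r$. Two such points have a sum $(W_1,W_2)\in X^\circ(R_1\times R_2)$. Isomorphism classes of \'etale points form a monoid, in which cancellation holds by decomposition into connected components. Denote the associated group by $\mathcal Z(\Omega)$.

\begin{de}\label{gooddef}
A \emph{good curve} of degree $e\geq1$ over $\Omega$ is a $V$-valued binary form $\phi$ of degree $e$ such that $f(\phi)=g^2h$, where $gh$ is separable, $\deg g\leq e$, and $\phi$ sends the roots of $gh$ to $X^\circ$. Let $W_g$ and $W_h$ be the \'etale points obtained by restricting $\phi$ to the zeros of $g$ and $h$. The \emph{section} of $\phi$ is $(W_g,W_g,W_h)$. Write $\cR(\Omega)\subset\mathcal Z(\Omega)$ for the subgroup generated by all sections of good curves.
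\end{de}

\subsection{Lowering the Degree}

Consider a triple $(W,x,O)$, where $W\in X^\circ(R)$ has degree $r\geq2$, the element $x$ generates the algebra $R$, and $O\in X^\circ(\Omega)$. Let $P_i$ and $x_i$ be the geometric values of $W$ and $x$, and put $g(t)=\prod(t-x_i)$. Define
\[
\psi(t)=O+\sum_{j=1}^r\frac{\lambda_jP_j}{t-x_j},
\]
where the $\lambda_j$ are subject to the $r$ linear equations
\begin{equation}\label{system}
T_{P_i}(O)+\sum_{j\neq i}\frac{T_{P_i}(P_j)}{x_i-x_j}\,\lambda_j=0\qquad(1\leq i\leq r).
\end{equation}
These equations make the poles of $f(\psi)$ at most simple. Since $f(\psi)$ vanishes at infinity, we get
\[
f(\psi)=h/g,\qquad\deg h\leq r-1.
\]
The coefficient of $t^{r-1}$ in $h$ is $\gamma=T_O(\sum\lambda_jP_j)$.

\begin{de}
The triple $(W,x,O)$ is \emph{regular} if the matrix of (\ref{system}) is invertible, $\gamma\neq0$, and $gh$ is separable. Its \emph{residual} is then the \'etale point $W'$ of degree $r-1$ obtained by restricting $\psi$ to the zeros of $h$.
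\end{de}

By uniqueness, $\psi$ is defined over $\Omega$. The vector $g\psi$ is a good curve of degree $r$, with $f(g\psi)=g^2h$ and a further simple root at infinity. No $\lambda_i$ is zero, as otherwise $x_i$ would be a triple root. Hence
\begin{equation}\label{relation}
2W+W'+O\in\cR(\Omega).
\end{equation}
Multiplying $x$ by a scalar multiplies $\gamma$ by that scalar and leaves $W'$ unchanged.

When $r=2$ and $P_1,P_2,O$ are general, these points span a plane meeting $X$ in a smooth cubic $\Gamma$. The system (\ref{system}) has a unique solution, with $\lambda_1\lambda_2\neq0$, and $\psi$ parametrizes a smooth conic in that plane. Writing $H$ for the class of a line, the remaining intersection point satisfies
\begin{equation}\label{conic}
W'\sim2H-2P_1-2P_2-O\qquad\text{on }\Gamma.
\end{equation}
For general $O$ it differs from $P_1,P_2,O$, so the triple is regular.

For larger $r$ we use two degenerations. In the next lemma, to say that a residual \emph{tends to} a point of $X^\circ(R')$ means that its algebra can be identified with $R'$ in such a way that the points converge.

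\begin{lem}\label{degen}
Suppose that the factors of $\Omega$ are complete for nontrivial nonarchimedean absolute values, and let $\eps\in\Omega^\times$ tend to $0$.
\begin{enumerate}
\item Let $(W,x,P)$ be regular with residual $W'$, and let the line $PO$ be transversal. Then $((W,P),(x,\eps^{-1}),O)$ is regular for small $\eps$, and its residual tends to $(W',P\circ O)$.
\item Let $(W_1,x,O)$ and $(W_2,y,O)$ be regular, with residuals $W_1',W_2'$ and leading coefficients $\gamma_1,\gamma_2$. Suppose $\gamma_1+\gamma_2\neq0$. Then $((W_1,W_2),(x,y+\eps^{-1}),O)$ is regular for small $\eps$, and its residual tends to $(W_1',W_2',O)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\psi,\lambda_j,\gamma$ belong to $(W,x,P)$. For the new triple, write the coefficient of $P_j$ as $\mu_j/\eps$ and that of $P$ as $-\mu_0/\eps^2$. Then (\ref{system}) becomes
\begin{align*}
\eps T_{P_i}(O)+\frac{\mu_0T_{P_i}(P)}{1-\eps x_i}+\sum_{j\neq i}\frac{\mu_jT_{P_i}(P_j)}{x_i-x_j}&=0\qquad(1\leq i\leq r),\\
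T_P(O)+\sum_j\frac{\mu_jT_P(P_j)}{1-\eps x_j}&=0.
\end{align*}
At $\eps=0$ this has the unique solution $\mu_j=\mu_0\lambda_j$, $\mu_0=-T_P(O)/\gamma\neq0$. So it has a unique solution for small $\eps$, and the corresponding $\psi_\eps$ satisfies
\[
\eps\psi_\eps(t)\to\mu_0\psi(t),\qquad\psi_\eps(\xi/\eps^2)\to O-\mu_0P/\xi.
\]
By the implicit function theorem, the first limit gives $r-1$ simple zeros of $f(\psi_\eps)$, defined over the algebra of $W'$, whose images tend to $W'$. The second gives one more, whose image tends to $P\circ O$. These $r$ zeros are distinct from each other and from the poles of $\psi_\eps$. The new polynomial $h$ has degree at most $r$, so the claim follows.

(2) The entries of (\ref{system}) that link the two groups of points are of order $\eps$. So the solution is unique for small $\eps$ and tends to the two given solutions. In the coordinates $t$ and $t-\eps^{-1}$ respectively, $\psi_\eps$ tends to the two given curves. This gives simple zeros whose images tend to $W_1'$ and $W_2'$. One zero is missing. We have
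\[
\psi_\eps(\xi/\eps)\to O,\qquad\eps^{-1}f(\psi_\eps(\xi/\eps))\to\frac{\gamma_1}{\xi}+\frac{\gamma_2}{\xi-1},
\]
and the simple zero $\xi=\gamma_1/(\gamma_1+\gamma_2)$ supplies it.
\end{proof}

\begin{cor}\label{generic}
For each $r\geq2$, the general triple is regular, and the residual defines a dominant map $X^r\times\affine^r\times X\dashrightarrow\Sym^{r-1}X$.
\end{cor}

\begin{proof}
We may work over an algebraically closed complete valued field. Regularity is an open condition. The case $r=2$ follows from (\ref{conic}). Lemma \ref{degen}(1) passes from $r$ to $r+1$, because $O\mapsto P\circ O$ is dominant.
\end{proof}

\begin{prop}\label{up}
Let $X$ be admissible over $K$, with a point over a separable extension $E/K$ of degree $r$ prime to $3$. There are $Z\in X^\circ(E)$ and $m\in\zz$ with the following property. For every field $L\supset K$ with $X(L)\neq\emptyset$, there is $a\in X^\circ(L)$ such that
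\[
a-mZ_L\in\cR(L).
\]
\end{prop}

\begin{proof}
Put $U_1=X^\circ$. Let $U_j\subset(X^\circ)^j$ be the set of those $W$ for which some $(W,x,O)$ is regular with residual in $U_{j-1}$. By Corollary \ref{generic} and induction, $U_j$ is a dense symmetric open set. The Weil restriction of $X_E$ is unirational over $K$, so we can choose $Z\in X^\circ(E)$ whose tuple of geometric values lies in $U_r$.

Given $L$, the set $X(L)$ is Zariski dense. So at each step we can choose $x$ and $O$ over $L$, and lower the degree from $r$ to $1$. By (\ref{relation}), $2^{r-1}Z_L$ is congruent modulo $\cR(L)$ to an integer combination of points of $X^\circ(L)$. Choose $m=\pm2^{r-1}$ with $mr\equiv1\pmod3$. Since degrees in $\cR(L)$ are divisible by $3$, the combination congruent to $mZ_L$ has degree $1$ modulo $3$.

By Lemma \ref{coset}, it remains to show that the image of $X^\circ(L)$ in $\mathcal Z(L)/\cR(L)$ is closed under $(g,g')\mapsto-g-g'$. Take general $P_1,P_2\in X(L)$. Projection from $P_i$ shows that $D_{P_i}$ is rational over $L$, and a tangent line shows that a general $L$-point of $D_{P_i}$ is congruent to $-2P_i$. By Proposition \ref{kollar}(2), the set $\mathcal A$ of points congruent to $2P_1+2P_2$ is Zariski dense. Any $P\in X^\circ(L)$ is congruent to $(P\circ A)\circ A'$ for general $A,A'\in\mathcal A$. Hence every congruence class of points is Zariski dense. Any two classes therefore have representatives on a transversal line, and the third point of that line represents minus their sum.
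\end{proof}

\section{Approximation}\label{approx}

In this section $\Omega$ is a finite product of complete nontrivially valued nonarchimedean fields of characteristic zero, and $K\subset\Omega$ is a dense subfield. We assume that $X$ is admissible over $K$ and that $X(K)\neq\emptyset$.

\subsection{Approximable Points}

A \emph{$K$-form} of a finite \'etale $\Omega$-algebra $R$ is a $K$-subalgebra $R_0$ with $R_0\otimes_K\Omega=R$. It is dense in $R$.

\begin{de}
An \'etale point $W\in X^\circ(R)$ is \emph{approximable} if it lies in the closure of $\bigcup X^\circ(R_0)$, where $R_0$ runs over all $K$-forms of $R$. Write $\cG_K\subset\mathcal Z(\Omega)$ for the subgroup generated by the approximable points. Write $\cS_K$ for the set of approximable points of degree one, that is, the closure of $X^\circ(K)$ in $X^\circ(\Omega)$.
\end{de}

Sums and limits of approximable points are approximable. We shall also use the following observation.

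\begin{quote}
$(*)$\quad Let $h\in\Omega[t]$ be separable with invertible leading coefficient, and let $h_n\in K[t]$ be polynomials of the same degree tending to $h$. For large $n$ the polynomial $h_n$ has a root $t_n\in\Omega[t]/(h)$, with $t_n\to t$, and $K[t_n]$ is a $K$-form of $\Omega[t]/(h)$.
\end{quote}

\begin{lem}\label{open}
The approximable points form an open subset of $X^\circ(R)$. Moreover, if $d=\dim X$, then each point of $\cS_K$ has the form $\Psi(u)$, where $\Psi:\affine^d\dashrightarrow X$ is defined over $K$ and is \'etale at $u\in\Omega^d$.
\end{lem}

\begin{proof}
Let $W$ be approximable, and let $\Phi:\affine^d\dashrightarrow X$ be dominant and defined over $K$. Let $A\in X(K)$ be the image of a general $K$-point. Then $\Phi$ is \'etale at that point, and the lines joining $A$ to the geometric values of $W$ are transversal. The $R$-points at which $\Phi$ is \'etale map onto a neighbourhood $\mathcal N$ of $A$ in $X(R)$. So $\mathcal N$ lies in the closure of $X(R_0)$ for \emph{every} $K$-form $R_0$.

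For $W_1,W_2$ in a small neighbourhood of $W$, the point $A'=(W_1\circ A)\circ W_2$ is defined and lies in $\mathcal N$, and
\[
W_2=(W_1\circ A)\circ A'.
\]
Choose $W_1$ in this neighbourhood and defined over some $K$-form $R_0$. Then every $W_2$ in the neighbourhood is in the closure of $X(R_0)$. For the last assertion take $W_2=W$ and $\Psi(u)=(W_1\circ A)\circ\Phi(u)$.
\end{proof}

\begin{lem}\label{operations}
\begin{enumerate}
\item The section of a good curve over $\Omega$ is approximable.
\item If $(W,x,O)$ is regular and $W$ and $O$ are approximable, then so is the residual.
\item If an approximable point of degree two spans a transversal line, then the third point of that line is in $\cS_K$.
\item Let $\Gamma$ be a smooth plane section of $X$ over $\Omega$. If $P\in\Gamma(\Omega)$ is linearly equivalent to $\sum n_iP_i+nH$ with all $P_i\in\cS_K\cap\Gamma(\Omega)$, then $P\in\cS_K$.
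\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose the coordinate $t$ so that $f(\phi)=g^2h$ has no root at infinity. If $g=1$, approximate $\phi$ by curves over $K$ and apply $(*)$.

In general, $\phi$ sends the roots of $g$ to smooth points, and $\deg g\leq e$. So there is a polynomial vector $\chi$ of degree at most $e$ with $T_\phi(\chi)\equiv-h\pmod g$. Put $\phi_\eps=\phi+\eps^2\chi$. If $x$ is the class of $t$ in $\Omega[t]/(g)$, then
\[
\eps^{-2}f(\phi_\eps(x+\eps y))\to h(x)\,(g'(x)^2y^2-1).
\]
So each double root splits into two simple roots defined over the same algebra. The section of $\phi_\eps$ is approximable by the first case, and it tends to $(W_g,W_g,W_h)$.

(2) Approximate $W$ by points over $K$-forms $R_n$, the element $x$ by elements of $R_n$, and $O$ by points of $X(K)$. The resulting triples are eventually regular. Their curves and polynomials $h$ are defined over $K$ and converge to the given ones. Now apply $(*)$.

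(3) A nearby point over a $K$-form spans a transversal line defined over $K$, and the third point of this line is $K$-rational.

(4) By Lemma \ref{coset}, applied to $\mathrm{Pic}(\Gamma)/\zz H$, it is enough to treat $P\sim H-P_1-P_2$. If the line $P_1P_2$ is transversal, use (3). Otherwise move $P_2$ slightly along $\Gamma$, which Lemma \ref{open} allows, and pass to the limit.
\end{proof}

\subsection{Approximation from Two Sides}

The next proposition replaces the group action in the patching argument.

\begin{prop}\label{down}
Let $K$ and $L$ be dense subfields of $\Omega$. Let $X$ be admissible over a common subfield, with points over both $K$ and $L$. If some $a\in X^\circ(L)$ belongs to $\cG_K$, then $\cS_K\cap\cS_L\neq\emptyset$.
\end{prop}

\begin{proof}
`Approximable' will refer to $K$. A \emph{configuration of size $r$} consists of points $P,O_1\in X^\circ(\Omega)$ and an \'etale point $W$ of degree $r$ such that
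\begin{itemize}
\item $O_1$, $W$ and $(P,O_1,W)$ are approximable;
\item the line $PO_1$ is transversal, and $b=P\circ O_1$ lies in $\cS_L$.
\end{itemize}
These conditions are open by Lemma \ref{open}. So we may always perturb a configuration to satisfy any given dense Zariski open condition.

\emph{Existence.} Choose a general $O_1\in X(K)$ and put $P=a\circ O_1$. By Lemma \ref{operations}(1) we have $P\in\cG_K$. Every element of $\cG_K$ is a difference of two approximable points. So there is an approximable $W$ such that $(P,W)$ is approximable. Adding a $K$-point to $W$ if necessary, we get a configuration of size $r\geq1$.

\emph{Lowering the size.} Let $r\geq2$. Take the configuration general, and choose a general $O\in\cS_K$ and general generators $x$ and $y$. By Corollary \ref{generic}, the triples $((P,O_1),x,O)$ and $(W,y,O)$ are regular. Call their residuals $P'$ and $W'$. After rescaling $y$, Lemma \ref{degen}(2) applies. By Lemma \ref{operations}(2), the point $W'$ is approximable, and $(P',O,W')$ is a limit of approximable points.

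On the smooth plane section through $P,O_1,O$, formula (\ref{conic}) gives
\[
H-P'-O\sim2P+2O_1-H\sim H-2b.
\]
As $O$ is general, this shows that the line $P'O$ is transversal. It also shows that $P'\circ O\in\cS_L$, by Lemma \ref{operations}(4) for the field $L$. So $(P',O,W')$ is a configuration of size $r-1$.

\emph{Size one.} We now have a general configuration $(P,O_1,O_2)$. Let $\Gamma$ be the smooth plane section through these three points. The triple $((O_1,O_2),(0,1),P)$ is regular, with residual
\[
P'\sim2H-2O_1-2O_2-P\sim H+b-O_1-2O_2.
\]
Apply Lemma \ref{degen}(1) with $O=O_1$, together with Lemma \ref{operations}(2). We find that $(P',b)$ is approximable. The third point of the line $P'b$ is
\[
c\sim O_1+2O_2-2b,
\]
and the line is transversal because $O_2$ is general. By Lemma \ref{operations}(3), we have $c\in\cS_K$. Finally,
\[
H-2b\sim H+c-O_1-2O_2.
\]
By Lemma \ref{operations}(4), the point of $\Gamma$ in this class lies in both $\cS_L$ and $\cS_K$.
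\end{proof}

\section{Patching}\label{patching}

In this section we prove Theorem \ref{LG}. Let $C$ be the smooth projective curve over $k$ with function field $F$, and let $C^{\mathrm{an}}$ be its Berkovich analytification.

\subsection{Analytic Curves}

We recall some facts from \cite[\S\S1--2]{Mehmeti}. For a connected affinoid domain $U\subset C^{\mathrm{an}}$, the ring $\cO(U)$ is a domain; write $F_U$ for its fraction field. For $U=C^{\mathrm{an}}$ put $F_U=F$. A finite union of affinoid domains is affinoid or is all of $C^{\mathrm{an}}$. A point $\eta$ of type $3$ is itself an affinoid domain, whose ring is the completion $F_\eta$. Finally, every open cover of $C^{\mathrm{an}}$ has a finite refinement by connected affinoid domains, any two of which meet in a finite set of points of type $3$.

Let $U_1,U_2$ be connected affinoid domains whose intersection is a nonempty finite set of points of type $3$. Put
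\[
F_i=F_{U_i},\qquad\Omega=\prod_{\eta\in U_1\cap U_2}F_\eta.
\]
Both $F_i$ embed in $\Omega$, and $F$ is dense in $\Omega$ by weak approximation.

Choose an effective divisor $D$ on $C$ with $H^1(C,\cO(D))=0$, and let $A_i=\Gamma(U_i,\cO(D))\subset F_i$. By Tate's acyclicity theorem, or by GAGA if $U_1\cup U_2=C^{\mathrm{an}}$, the difference map $A_1\oplus A_2\to\Omega$ is a continuous surjection of Banach spaces over $k$. Scale the norms so that the maps $A_i\to\Omega$ have norm at most one. By the open mapping theorem, there is $c\geq1$ such that every $e\in\Omega$ can be written as
\begin{equation}\label{split}
e=\alpha_2-\alpha_1,\qquad\alpha_i\in A_i,\qquad\|\alpha_i\|\leq c|e|.
\end{equation}
Moreover $F_1\cap F_2=F_{U_1\cup U_2}$ inside $\Omega$. Indeed, two elements that agree in $\Omega$ are sections of a common $\cO(D')$, and such sections glue.

\subsection{Gluing Points}

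The next lemma is a successive approximation argument of the kind used in \cite{HHK} and \cite{Mehmeti}.

\begin{lem}\label{glue}
Let $X$ be admissible over $F$, with points over $F_1$ and $F_2$. If $\cS_{F_1}\cap\cS_{F_2}\neq\emptyset$, then $X(F_{U_1\cup U_2})\neq\emptyset$.
\end{lem}

\begin{proof}
By Lemma \ref{open}, we can write a common point as $\Psi_1(u)=\Psi_2(w)$, where $\Psi_i:\affine^d\dashrightarrow X$ is defined over $F_i$ and is \'etale at the point in question. Then $\theta=\Psi_2^{-1}\Psi_1$ is an analytic map near $u\in\Omega^d$. Since $\mathrm{GL}_d(F)$ is dense in $\mathrm{GL}_d(\Omega)$, a linear change of variables over $F$ in $\Psi_1$ makes the derivative of $\theta$ at $u$ as close to the identity as we wish. So we may assume that
\begin{equation}\label{contract}
|\theta(y)-\theta(y')-(y-y')|\leq\frac{|y-y'|}{2c}
\end{equation}
on some ball $\mathcal B$ around $u$.

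Choose $u_0,w_0\in F^d$ so close to $u,w$ that $u_0\in\mathcal B$ and $c|\theta(u_0)-w_0|$ is less than the radius of $\mathcal B$. Given $u_j$ and $w_j$, decompose $e_j=\theta(u_j)-w_j$ coordinatewise as in (\ref{split}), and set $u_{j+1}=u_j+\alpha_1$ and $w_{j+1}=w_j+\alpha_2$. Then $u_{j+1}\in\mathcal B$, and (\ref{contract}) gives $|e_{j+1}|\leq|e_j|/2$.

The sequences therefore converge, to $u_\infty\in u_0+A_1^d$ and $w_\infty\in w_0+A_2^d$, and $\theta(u_\infty)=w_\infty$. The points $\Psi_1(u_\infty)\in X(F_1)$ and $\Psi_2(w_\infty)\in X(F_2)$ agree in $X(\Omega)$. So their affine coordinates lie in $F_1\cap F_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LG}]
The two conditions are necessary. Suppose that they hold and that $f$ is anisotropic. By Theorem \ref{surfaces} we have $N\geq5$, and by Lemma \ref{adm} the hypersurface $X$ is admissible. Choose $Z$ and $m$ as in Proposition \ref{up}, with $K=F$.

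Let $x\in C^{\mathrm{an}}$. The field of germs of meromorphic functions at $x$ is a henselian valued field, and its completion is one of the fields $F_v$. Here one uses the order of vanishing if $x$ is a closed point of $C$, and the absolute value defined by $x$ otherwise (see \cite[\S2]{Berkovich}). By Proposition \ref{kollar}(1) we have $X^\circ(F_v)\neq\emptyset$. So by Hensel's lemma $X$ has a meromorphic point on a neighbourhood of $x$.

Refining this cover, we obtain finitely many connected affinoid domains $U$ with $X(F_U)\neq\emptyset$, any two of which meet in finitely many points of type $3$. Order them so that all the successive unions are connected. It is then enough to show, for $U_1,U_2$ as above, that points over $F_1$ and $F_2$ give a point over $F_{U_1\cup U_2}$.

Proposition \ref{up} provides $a\in X^\circ(F_1)$ with $a-mZ\in\cR(F_1)$. Over $\Omega$, the point $Z$ is approximable with respect to $F_2$, because it is defined over the form $E\otimes_FF_2$. By Lemma \ref{operations}(1) we have $\cR(\Omega)\subset\cG_{F_2}$. Hence $a\in\cG_{F_2}$. Proposition \ref{down} gives $\cS_{F_1}\cap\cS_{F_2}\neq\emptyset$, and Lemma \ref{glue} gives the required point. After finitely many steps we get $X(F)\neq\emptyset$, a contradiction.
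\end{proof}

\section{Complete Fields}\label{complete}

The completions in Theorem \ref{LG} need not be discretely valued. In this section we extend Coray's theorem to cover them. The norm attached to an anisotropic cubic form goes back to Springer \cite{Springer}.

\begin{prop}\label{local}
Let $L$ be complete for a nontrivial nonarchimedean absolute value. If its residue field $\tilde L$ has property \emph{(CS)}, then so does $L$.
\end{prop}

\begin{proof}
Let $f$ be anisotropic on $V$, and put $\|v\|=|f(v)|^{1/3}$. For independent $u,v$, the cubic $f(tu+v)$ has no root, so it is irreducible and all its roots have the same absolute value. Hence
\begin{equation}\label{bound}
|T_u(v)|\leq\|u\|^2\|v\|.
\end{equation}
This also holds for dependent $u,v$, and it shows that $\|\cdot\|$ is an ultrametric norm.

The symmetric trilinear form $B(u,v,w)=T_{u+v}(w)-T_u(w)-T_v(w)$ satisfies $|B(u,v,w)|\leq\max(\|u\|,\|v\|)^2\|w\|$. We claim that
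\begin{equation}\label{bound3}
|B(u,v,w)|\leq\|u\|\,\|v\|\,\|w\|.
\end{equation}
This follows by rescaling if $|L^\times|$ is dense, or if two of the three norms are congruent modulo $|L^\times|$. In the remaining case there is a uniformizer $\pi$, and rescaling gives (\ref{bound3}) up to a factor $|\pi|^{-1/3}$. The three norms then lie in three distinct classes, so both sides of (\ref{bound3}) lie in $|L|$ and the factor can be dropped.

Let $s$ run over representatives of the nonzero norms modulo $|L^\times|$, and put
\[
V_s=\{\|v\|\leq s\}/\{\|v\|<s\}.
\]
By (\ref{bound}) and (\ref{bound3}), a scalar multiple of $f$ induces an anisotropic cubic form $f_s$ on the $\tilde L$-vector space $V_s$. Lifts of bases of the $V_s$ form an orthogonal family, so $\sum\dim V_s\leq\dim V$.

If $\operatorname{char}\tilde L\neq3$, then equality holds. Indeed $T_u(u)=3f(u)$, so the linear forms induced on $V_s$ by the $T_u$ with $\|u\|=s$ have no common kernel. For each $s$, select $\dim V_s$ of them with no common kernel. The selected forms then have no common kernel on $V$, so there are at least $\dim V$ of them. Thus in this case $V$ has an orthogonal basis.

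Now let $E/L$ have degree prime to $3$. By Ostrowski's formula, the ramification index and the residue degree are prime to $3$. If $\operatorname{char}\tilde L=3$, the extension has no defect, so $E$ has an orthogonal basis over $L$. In every case, therefore, a nonzero $z\in V\otimes E$ can be written as a sum $\sum c_iv_i$ of nonzero terms, in which either the $v_i\in V$ or the $c_i\in E$ form an orthogonal family.

Let $I$ be the set of indices for which $|c_i|\,\|v_i\|$ is largest. For $i,j\in I$, the class of $|c_i/c_j|=\|v_j\|/\|v_i\|$ modulo $|L^\times|$ is killed both by $3$ and by the ramification index, so it is trivial. After rescaling the terms and $z$, we may assume that $|c_i|=1$ and $\|v_i\|=s$ for $i\in I$. By orthogonality,
\[
\tilde z=\sum_{i\in I}\tilde v_i\otimes\tilde c_i\in V_s\otimes\tilde E
\]
is nonzero. Since $\tilde L$ has (CS), we have $f_s(\tilde z)\neq0$. Then (\ref{bound}) and (\ref{bound3}) give $|f(z)|=s^3$. So $f$ is anisotropic over $E$.
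\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Property (CS) passes to filtered unions of fields, so we need only treat finitely generated extensions. Finite extensions of $k$ have (CS) by Proposition \ref{local}.

Let $F$ be the function field of a curve over $k$, and let $f$ be isotropic over an extension $E/F$ of degree prime to $3$. For each $v$ as in Theorem \ref{LG}, the residue field of $F_v$ is finite over $k$ or has transcendence degree at most one over $\kappa$. So $F_v$ has (CS), by Proposition \ref{local}. Some factor of $E\otimes_FF_v$ has degree prime to $3$, so $f$ is isotropic over $F_v$. Now apply Theorem \ref{LG}.
\end{proof}

\section{Finite Residue Fields}\label{finite}

In this section we check the hypothesis of Theorem \ref{transfer} for finite fields, and complete the proof of Theorem \ref{main}. Algebraic extensions of finite fields have (CS), because anisotropic cubic forms over them have at most three variables. What remains is the following.

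\begin{prop}\label{global}
A global function field of characteristic $p\geq5$ has property \emph{(CS)}.
\end{prop}

The plan is to find a surface section on which there is no Brauer--Manin obstruction. We write $\Br(Y)\{3\}$ for the $3$-primary part of the Brauer group, and refer to \cite{CTS} for residues and purity.

\subsection{Preliminaries}

We use two known results.

\begin{thm}[Tian \cite{Tian}]\label{tian}
Let $S'$ be a smooth projective geometrically rational surface over a global function field of characteristic different from $3$. If $S'$ has a family of local zero-cycles of degree one orthogonal to $\Br(S')$, then it has a zero-cycle of degree prime to $3$.
\end{thm}

\begin{thm}[Deligne's weak Lefschetz theorem; see \cite{Katz}]\label{lef}
Let $Y$ be a smooth locally closed subvariety of pure dimension $d$ in a projective space, over an algebraically closed field of characteristic different from $3$. For a general hyperplane section $Y'$, the relative \'etale cohomology $H^i(Y,Y';\zz/3)$ vanishes for $i<d$.
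\end{thm}

(If $j$ is the inclusion of $Y$ in its closure, then $Rj_*\zz/3$ commutes with restriction to a general hyperplane, and Artin vanishing applies on the affine complement.)

\begin{lem}\label{brauer}
Let $X$ be admissible over an infinite field $L$ of characteristic different from $2$ and $3$, and let $\beta\in\Br(X^\circ)\{3\}$. Let $\Lambda$ be the section of a transversal line. Then the value of $\beta$ on the section of a good curve of degree $e$ is $e\,\beta(\Lambda)$.
\end{lem}

\begin{proof}
In the affine space of all $V$-valued binary forms $\phi$ of degree $e$, consider the open set $\mathcal U$ on which $\phi$ has no base point, its image avoids the singular locus of $X$, and $f(\phi)\neq0$. Since $X$ is normal, the complement of $\mathcal U$ has codimension at least two. Hence $\Br(\mathcal U)\{3\}=\Br(L)\{3\}$.

The zeros of $f(\phi)$ form a finite flat $\mathcal U$-scheme with a morphism to $X^\circ$. The trace of the pullback of $\beta$ is thus a constant class on $\mathcal U$. Evaluate it at the given curve and at a cover of degree $e$ of the line.
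\end{proof}

\subsection{Proof of Proposition \ref{global}}

Let $K=\kappa(C)$, where $C$ is a smooth projective geometrically connected curve over a finite field $\kappa$. Suppose that $f$ is anisotropic over $K$, but isotropic over an extension of degree prime to $3$. Then $N\geq5$ and $X$ is admissible. By Proposition \ref{kollar}(1), $X^\circ$ has a closed point of degree prime to $3$. We may take it separable, because the index of a smooth variety is the greatest common divisor of the degrees of its separable closed points \cite[Theorem 9.2]{GLL}.

Choose $Z$ and $m$ as in Proposition \ref{up}. Let $\Lambda$ be the section of a transversal line over $K$, and let $z=mZ+m'\Lambda$ be the combination of degree one.

\subsubsection{Local points}
Choose a dense affine open set $C_0\subset C$ over which $f$ defines a family of admissible cubics. Let $\cX$ be the locus where this family is smooth over $C_0$. After shrinking $C_0$, both $Z$ and $\Lambda$ extend to finite $C_0$-schemes mapping to $\cX$. Put $\Sigma=C\setminus C_0$.

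For $v\in\Sigma$ we have $X(K_v)\neq\emptyset$, by Proposition \ref{local}. Let $a_v\in X^\circ(K_v)$ be given by Proposition \ref{up}. By Lemma \ref{brauer},
\begin{equation}\label{same}
\beta(a_v)=\beta(z)
\end{equation}
for every finite unramified $L/K_v$ and every $\beta\in\Br(X^\circ_L)\{3\}$.

The implicit function theorem gives an analytic chart $\mathcal D_v$ centred at $a_v$, defined by a morphism $\operatorname{Spec}\cO_v[[y_1,\dots,y_{N-2}]][1/\pi_v]\to X^\circ$. By purity, every $3$-primary Brauer class of $\cO_L[[y_1,\dots,y_{N-2}]][1/\pi_v]$ comes from $L$. So (\ref{same}) holds with $a_v$ replaced by any $L$-point of $\mathcal D_v$.

\subsubsection{The surface}
For each $v\in\Sigma$, choose $N-4$ linear forms over $K_v$ that cut $X$ transversally at $a_v$. Fix a closed point $\infty\in C_0$. By strong approximation there are linear forms $\ell_1^0,\dots,\ell_{N-4}^0$ over $K$, regular on $C_0\setminus\{\infty\}$ and very close to the chosen ones at each $v\in\Sigma$. Take a large effective divisor $D$ supported on $\Sigma$, and then $n\gg0$. Consider linear forms
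\[
\ell_j\in\ell_j^0+H^0(C,\cO(n\infty-D))^{N},
\]
allowing extensions of the constant field. By Hensel's lemma, they always cut $X$ transversally at a point of $\mathcal D_v$ defined over the corresponding unramified extension of $K_v$.

View the $\ell_j$ as sections of $\cO(1)\otimes\cO(n\infty)$ on $\pp^{N-1}\times C_0$. For each $j$, the allowed forms span a linear system that defines an immersion. Let $\cY\subset\cX$ and $S\subset X$ be the common zero loci. General $\ell_j$, chosen one after another, have the following properties.
\begin{enumerate}
\item[(a)] $\cY$ is a smooth threefold, and $H^i(\cX_{\bar\kappa},\cY_{\bar\kappa};\zz/3)=0$ for $i\leq3$.
\item[(b)] $S$ is an admissible cubic surface.
\item[(c)] Over every point $c\in C_0$, the $\ell_j$ cut out a geometrically integral cubic surface $S_c$.
\end{enumerate}
Property (a) follows from Bertini's theorem and Theorem \ref{lef}. Property (b) can be checked on one fibre. There a general surface section is normal by Bertini, and has no triple point because the cubic has none.

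For (c), fix a geometric point $c$. Every $3$-plane containing a plane with smooth section has an integral section. So some complete curve in the Grassmannian misses the closed set of bad $3$-planes. As the Grassmannian has Picard group $\zz$, that set has codimension at least two. Linear dependence of the $\ell_j$ at $c$ also occurs in codimension at least two. Since $c$ moves on a curve, general $\ell_j$ avoid these conditions for all $c$.

The union of the extensions of $\kappa$ of $2$-power degree is infinite, so we can choose the $\ell_j$ over one of these extensions. Replace $\kappa$ by it. This is a tower of quadratic extensions, so $f$ stays anisotropic. By (a), d\'evissage and the Hochschild--Serre spectral sequence, $H^2(\cX,\mu_{3^i})\to H^2(\cY,\mu_{3^i})$ is bijective for every $i$. Hence
\begin{equation}\label{onto}
\Br(\cX)\{3\}\to\Br(\cY)\{3\}\quad\text{is surjective.}
\end{equation}

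\subsubsection{The obstruction}
Let $B\subset\Br(S^\circ)\{3\}$ be any finite subgroup. We claim that there are zero-cycles $z_v$ of degree one on $S^\circ_{K_v}$ such that
\[
\sigma(\beta)=\sum_v\inv_v\,\beta(z_v)=0\qquad\text{for all }\beta\in B.
\]
The argument is a version of Harari's formal lemma \cite{Harari}.

For $v\in\Sigma$, let $z_v$ be a point of $S^\circ$ in $\mathcal D_v$. For a closed point $c\in C_0$, the variety $S_c^\circ$ has a zero-cycle of degree one by (c) and the Lang--Weil estimates. Let $z_c$ be a lift of it. Each $\beta\in B$ has residues $\partial_c\beta\in H^1(S_c^\circ,\qq/\zz)$, almost all zero, and $\inv_c\,\beta(z_c)$ is the value of $\partial_c\beta$ on the reduction of $z_c$.

Let $B_0\subset B$ be the subgroup of classes for which every $\partial_c\beta$ comes from the finite field $\kappa(c)$. Take $\beta\in B_0$. Since $\Sigma\neq\emptyset$, there is a class in $\Br(K)\{3\}$ with the same residues on $C_0$. Subtracting it does not change $\sigma(\beta)$. The difference extends to $\cY$ by purity, so by (\ref{onto}) it is the restriction of some $\beta'\in\Br(\cX)\{3\}$. Both $z_c$ and $z$ are integral at every $c\in C_0$, so $\beta'$ vanishes on them there. By (\ref{same}) and global reciprocity,
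\[
\sigma(\beta)=\sum_{v\in\Sigma}\inv_v\,\beta'(z)=\sum_{\text{all }v}\inv_v\,\beta'(z)=0.
\]
Thus $\sigma$ is a character of $B/B_0$.

We may add to any $z_c$ a lift of a zero-cycle of degree zero on $S_c^\circ$. By Chebotarev's theorem, a class in $H^1(S_c^\circ,\qq/\zz)$ that vanishes on all such cycles comes from $\kappa(c)$. So the resulting changes in $\sigma$ have common kernel $B_0$, and they generate the whole character group of $B/B_0$. This proves the claim.

\subsubsection{Conclusion}
By (b), the surface $S$ is geometrically rational. Over a finite purely inseparable extension $K'/K$ it has a smooth projective resolution $S'$ containing $S^\circ_{K'}$, and $\Br(S')$ is finite modulo $\Br(K')$. The map $\Br(S^\circ)\{3\}\to\Br(S^\circ_{K'})\{3\}$ is surjective, by the topological invariance of \'etale cohomology. So the claim gives local zero-cycles $z_v$ of degree one on $S'$ that are orthogonal to $\Br(S')\{3\}$.

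Choose $q\equiv1\pmod3$ killing the prime-to-$3$ part of $\Br(S')/\Br(K')$. Let $\Lambda'$ be the section of $S$ by a transversal line. The cycles $qz_v-\frac{q-1}{3}\Lambda'$ have degree one and are orthogonal to all of $\Br(S')$. By Theorem \ref{tian}, the surface $S$ has a point over an extension of $K$ of degree prime to $3$. By Theorem \ref{surfaces} it has a $K$-point. This contradicts the anisotropy of $f$. \qed

\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{transfer} and induction on $m$, we may assume that $k=k_0$. For a $p$-adic field with $p\geq5$, combine Proposition \ref{global} with Theorem \ref{transfer}.

Now let $k_0$ be algebraically closed or real closed, and let $F/k_0$ have transcendence degree at most one. By Tsen's theorem, a cubic form in at least four variables is isotropic over $F(\sqrt{-1})$, and hence over $F$. Forms in fewer variables are covered by Theorem \ref{surfaces}. \qed

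\subsection{Example: the Hermite--Joubert Problem}

This problem asks whether an extension of degree $n$ contains an element $a\neq0$ with $\Tr(a)=\Tr(a^3)=0$. Brassil and Reichstein \cite{BR} answered it up to extensions of degree prime to $3$. Over our fields those extensions can be removed.

\begin{cor}
Let $F$ be the function field of a curve over $\cc((t_1))\cdots((t_m))$. Suppose that $n$ is neither a power of $3$ nor a sum of two powers of $3$. Then every extension $E/F$ of degree $n$ contains $a\neq0$ with $\Tr(a)=\Tr(a^3)=0$.
\end{cor}

\begin{proof}
As in \cite{BR}, pass to the fixed field of a Sylow $3$-subgroup of the Galois group of a normal closure. There $E$ becomes a product of fields whose degrees $n_i$ are powers of $3$, so there are at least three factors. The equations $\sum n_iy_i=\sum n_iy_i^3=0$ have a nonzero complex solution. So the cubic form $\Tr(a^3)$ on the kernel of the trace is isotropic over an extension of degree prime to $3$. Apply Theorem \ref{main}.
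\end{proof}

\end{document}
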